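\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\AGL}{A{}GL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\parskip\medskipamount

\title[Classical groups with three or four relations]{Finite classical groups defined by three or four relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every finite quasisimple classical group of sufficiently large dimension, over any finite field, has a presentation with two generators and four relations. Three relations suffice for the universal covering groups, and for the groups $\Omega^{\eps}_N(q)$ with $q$ odd. These numbers exceed the least possible ones by at most one, and they are optimal for $\Omega^{\eps}_N(q)$ and $\mathrm{P}\Omega^+_{4N}(q)$ with $q$ odd. The best general bound known before was $51$.
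\end{abstract}

\maketitle

\section{Introduction}

The automorphism group of an abstract regular polytope is a quotient of a Coxeter group with a string diagram, and the polytope is specified by the relations that have to be added to the Coxeter relations~\cite{MS}. Most finite simple groups occur as such automorphism groups (see the survey~\cite{Lee}), and most of them also occur as automorphism groups of chiral polyhedra~\cite{LL}. In their work on the Ree groups, Leemans, Schulte and Van Maldeghem~\cite{LSV} name the search for new presentations of simple groups as one reason for studying these actions. The basic question about such presentations is how few relations they can have.

Guralnick, Kantor, Kassabov and Lubotzky~\cite{GKKL1} discovered that the number of relations needed for a group of Lie type does not grow with the rank or the field. In~\cite{GKKL2} they showed that two generators and $51$ relations suffice for all finite quasisimple groups of Lie type other than the Ree groups ${}^2G_2(q)$. They have better bounds for individual families, such as six generators and $25$ relations for $\SL_N(q)$. Explicit presentations of the classical groups on standard generators are given in~\cite{LO}.

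Much smaller numbers are expected. It is suggested in~\cite{GKKL2} that four may be the correct bound for the finite simple groups, and Wilson~\cite{Wil} has conjectured that their universal covering groups need only two generators and two relations. The known obstruction comes from the Schur multiplier $M(G)$. In any presentation of a finite group $G$, the number of relations exceeds the number of generators by at least the minimal number of generators of $M(G)$, and $G$ is called \emph{efficient} if equality can be attained. Many small simple groups have been proved efficient by computer~\cite{CHRR}. Among the groups of Lie type, however, the only infinite families known to be efficient appear to be $\PSL_2(p)$ and $\SL_2(p)$ with $p$ prime~\cite{CR,Sun}.

Here we establish the bound four for all classical groups of large dimension, and we come within one relation of Wilson's conjecture for them.

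\begin{theorem}\label{main}
There is an absolute constant $N_0$ such that the following holds for every finite simple classical group $G_0$ whose natural module has dimension $N\geq N_0$, over any finite field.
\begin{enumerate}
\item[(a)] The universal covering group of $G_0$ has a presentation with two generators and three relations.
\item[(b)] If $G_0=\mathrm{P}\Omega^{\eps}_N(q)$ with $q$ odd, then $\Omega^{\eps}_N(q)$ has a presentation with two generators and three relations.
\item[(c)] Every perfect central extension of $G_0$, and in particular $G_0$ itself, has a presentation with two generators and four relations.
\end{enumerate}
\end{theorem}

Thus $\SL_N(q)$, $\SU_N(q)$, $\Sp_N(q)$ and the spin groups are defined by three relations once $N$ is large. A quasisimple group needs at least two relations, at least three if its multiplier is non-trivial, and at least four if its multiplier is not cyclic. So the theorem is always within one relation of the truth. For $q$ odd and $N$ large, the multiplier of $\Omega^{\eps}_N(q)$ has order $2$ and that of $\mathrm{P}\Omega^+_{4N}(q)$ is a Klein $4$-group. In these cases the theorem is sharp.

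\begin{corollary}
If $N$ is sufficiently large and $q$ is odd, then $\Omega^{\eps}_N(q)$ and $\mathrm{P}\Omega^+_{4N}(q)$ are efficient. In particular, the simple groups $\Omega_{2N+1}(q)$ are efficient.
\end{corollary}

For polytopes, Theorem~\ref{main} and the change of generators recalled in Section~\ref{pres} give the following.

\begin{corollary}
Let $G$ be one of the groups in Theorem~\ref{main}(c). If $G$ is the automorphism group of a regular polytope of rank $r$, then $G$ is defined by $r+4$ relations on the $r$ distinguished generators. If $G$ is the automorphism group of a chiral polytope of rank $r$, then $G$ is defined by $r+3$ relations on the $r-1$ distinguished generators.
\end{corollary}

The proof uses the bound of~\cite{GKKL2} as an input, and it compresses an arbitrary bounded number of relations into a single one. Several of its ingredients are borrowed. The combination of Carmichael's presentation of the alternating groups~\cite{Car} with Neumann's presentation of $\AGL_1(p)$~\cite{Neu} comes from~\cite[Section~3]{GKKL2}, as does the merging of commuting generators of coprime orders. There they give a presentation with two generators and three relations of $A_{p+2}\times T$, for suitable primes $p$ and a metacyclic group $T$. The device of equating two relators, so that each inherits the centralizer of the other, is used in~\cite{Neu} and~\cite{CR}. What we add is a variant of the presentation in~\cite{GKKL2} that has only two relations, and a way to recover many relators from their product.

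Wilson's conjecture itself remains open. Our method says nothing about groups of bounded rank, since it needs a large alternating subgroup. We also make no attempt to estimate $N_0$ or the lengths of the relations.

\section{Basic notions}

\subsection{Presentations and permutations}\label{pres}

We write $y^z=z^{-1}yz$ and $[y,z]=y^{-1}y^z$, and permutations act on the right. We need three results on presentations.

\begin{enumerate}
\item[(P1)] Every finite quasisimple classical group has a presentation with two generators and at most $51$ relations~\cite[Theorem~A]{GKKL2}. Any absolute constant would serve us equally well.
\item[(P2)] If a finite group has a presentation with $r$ relations, then on any generating $e$-tuple it has a presentation with $e+r$ relations~\cite[Lemma~2.1]{GKKL1}.
\item[(P3)] The group $\langle z_1,\ldots,z_e\mid z_i^3=(z_iz_j)^2=1\ (i\neq j)\rangle$ is the alternating group of degree $e+2$ (see~\cite{Car} and~\cite[Section~3]{GKKL2}).
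\end{enumerate}

Recall that a set of $3$-cycles whose supports form a connected hypergraph generates the alternating group on the union of the supports. Hence $\langle\Alt(X),\Alt(Y)\rangle=\Alt(X\cup Y)$ if $X$ and $Y$ meet and have at least three points each. If the supports of two cycles meet in exactly one point, then the commutator of these cycles is a $3$-cycle, and they generate a group containing the alternating group on the union of their supports.

\subsection{The classical groups}\label{class}

Our reference for groups of Lie type is~\cite{GLS}. Let $\tG$ be one of the universal groups
\begin{gather*}
\SL_n(q),\quad \SU_{2n}(q),\quad \SU_{2n+1}(q),\quad \Sp_{2n}(q),\\
\Spin_{2n+1}(q)\ (q\text{ odd}),\quad \Spin^+_{2n}(q),\quad \Spin^-_{2n+2}(q),
\end{gather*}
with $n$ large. Then $\tG$ has trivial multiplier and is the universal covering group of $\tG/Z(\tG)$ \cite[Section~6.1]{GLS}. Its center is cyclic, except for $\Spin^+_{2n}(q)$ with $n$ even and $q$ odd, where it is a Klein $4$-group.

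We write the relative roots of $\tG$ in the usual way in terms of vectors $\eps_1,\ldots,\eps_n$, so that each root involves at most two of the \emph{indices} $1,\ldots,n$. The indices label the vectors of a basis in the linear case, and mutually orthogonal hyperbolic planes in the other cases. Let $U_r$ be the root subgroup of the root $r$. For a set $J$ of indices, let $G_J$ be generated by those $U_r$ for which $r$ only involves indices in $J$. If $|J|\geq5$, then $G_J$ is quasisimple and is the group in the same family as $\tG$ with $|J|$ in place of $n$.

The subgroups $U_{\eps_i-\eps_j}$ generate $\SL_n(q)$, or $\SL_n(q^2)$ in the unitary case. Using permutation matrices, we regard the even permutations of the indices as elements of $\tG$. Such a permutation $\sigma$ permutes the root subgroups as it permutes the roots. If $\sigma$ fixes $J$ pointwise, then it centralizes $G_J$ by the commutator relations. It also follows that
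\begin{equation}\label{spread}
\langle G_J,\Alt(J^*)\rangle=G_{J^*}\qquad\text{if } J\subseteq J^*\text{ and }|J|\geq5.
\end{equation}

The Curtis--Tits theorem~\cite[Theorem~2.9.3]{GLS} states that $\tG$ is the universal completion of the amalgam of the subgroups $\langle U_{\pm r},U_{\pm r'}\rangle$, where $r$ and $r'$ run over the fundamental roots.

Finally, we record two generation properties of the groups $G_J$.

\begin{lemma}\label{small}
There is an absolute constant $\ell$ such that for each $\tG$ there is an integer $j$, with $5\leq j\leq\ell$, for which the following holds whenever $|J|=j$.
\begin{enumerate}
\item[(a)] $G_J=\langle h,y\rangle$, where the order of $h$ is a power of $3$ and $y^4=1$.
\item[(b)] $G_J$ is generated by $2\ell+3$ conjugates of any $3$-cycle in $\Alt(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Liebeck and Shalev~\cite{LS}, all but finitely many finite simple classical groups other than $\mathrm{PSp}_4(q)$ are generated by an involution and an element of order $3$. So this applies to $G_J/Z(G_J)$ once $j$ exceeds an absolute constant. Take the least such $j\geq5$ that is even in the family $\Spin^+$ and odd in the other families. Then $Z(G_J)$ has no element of order $4$. Lifting the two generators to a $2$-element $y$ and a $3$-element $h$ gives (a).

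By Guralnick and Saxl~\cite[Theorem~4.2]{GS}, a simple classical group of dimension $e\geq5$ is generated by $e+1$ conjugates of any element of prime order. Here $e\leq2\ell+2$, and (b) follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We first construct, in Lemma~\ref{base}, a finite group $B$ with two generators and two relations that involves a large alternating group. In Lemma~\ref{gamma} we adjoin an element $x$ to $B$ without increasing the numbers of generators and relations. Lemma~\ref{onto} maps the resulting group $\Gamma$ onto the classical group, in such a way that the alternating group permutes large blocks of indices and $x$ involves only one block. By Lemma~\ref{local}, the kernel is determined up to a central extension by one commutator and by the relators that involve only ten blocks. In Lemma~\ref{single} we move these relators to disjoint sets of blocks and multiply them together. The alternating group then allows us to separate the factors again, so that the product serves as the third relation.

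With $\ell$ as in Lemma~\ref{small}, we fix the absolute constants
\[ c:=8\ell+16,\qquad t:=65c+1, \]
and a prime $p\equiv11\bmod12$ such that $\kappa:=(p-1)/2\geq10t$. The prime $p$ is unrelated to $q$. Note that $\kappa\equiv5\bmod6$, and that $3$, $\kappa$, $\kappa+2$ and $p$ are pairwise coprime.

\subsection{A finite group with two generators and two relations}

Let $\lambda$ be a primitive root modulo $p$. Then $\lambda^3$ is a primitive root as well. Choose an integer $s>1$ with
\[ s\lambda^3\equiv s-1 \bmod p,\qquad s\equiv0\bmod 3(\kappa+2), \]
and define
\begin{equation}\label{B}
B:=\langle\, a,g\mid (a^s)^{g^3}=a^{s-1},\ (g^{\kappa}a)^4=a^p\,\rangle.
\end{equation}
The abelianization of $B$ is cyclic of order $4\kappa$.

Put $I:=\F_p\cup\{\infty,\infty'\}$. Let $\bar a\in\Sym(I)$ be the translation $i\mapsto i+1$ of $\F_p$, and let $\bar g$ be the product of the map $i\mapsto\lambda i$ of $\F_p$ and the $3$-cycle $(0,\infty,\infty')$. Then $\bar a$ is even and $\bar g$ is odd. The permutation $\bar g^{\kappa}\bar a$ is a $4$-cycle on $\{0,1,\infty,\infty'\}$ and acts as $i\mapsto1-i$ on the other points. Hence $\bar a$ and $\bar g$ satisfy both relations, and we obtain a homomorphism $b\mapsto\bar b$ from $B$ to $\Sym(I)$. Let $C$ be its kernel.

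\begin{lemma}\label{base}
The group $B$ is finite and maps onto $\Sym(I)$, and $C$ is generated by four elements. The last term $A$ of the derived series of $B$ maps onto $\Alt(I)$ and centralizes $C$, and $|A\cap C|\leq2$. Moreover, $|B:A|$ is coprime to $3(\kappa+2)$.
\end{lemma}

\begin{proof}
By the second relation, $a^p$ commutes with $g^{\kappa}a$, and hence with $g^{\kappa}$. Iterating the first relation gives $(a^{s^{\kappa}})^{g^{3\kappa}}=a^{(s-1)^{\kappa}}$. Taking $p$-th powers, we find that the order of $a$ divides
\begin{equation}\label{ordera}
p\,\bigl(s^{\kappa}-(s-1)^{\kappa}\bigr).
\end{equation}
This number is coprime to $s$, so $g^3$ normalizes $\langle a\rangle$. Thus $\langle a^p\rangle$ is normalized by $g^3$ and by $g^{\kappa}$, and is a finite normal subgroup of $B$.

Modulo $\langle a^p\rangle$ we have $a^{g^3}=a^{\lambda^3}$, so $g^{6\kappa}$ is central in $B/\langle a^p\rangle$. Therefore $D_0:=\langle a^p,g^{6\kappa}\rangle$ is normal in $B$, and it is contained in $C$.

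We now compute in $B/D_0$. Put $v:=g^{3\kappa}$, $z:=g^{4\kappa}$, and $z_i:=z^{a^i}$ for $i\in\F_p$. Then $v^2=z^3=1$ and $g^{\kappa}=vz$, and $v$ inverts $a$. Hence
\[ (g^{\kappa}a)^2=vza\,vza=za^{-1}za=z_0z_1, \]
and the second relation becomes $(z_0z_1)^2=1$. Since $z_i^a=z_{i+1}$ and $z_i^{g^3}=z_{\lambda^3i}$, the group $\langle a,g^3\rangle$ acts $2$-transitively on the subscripts. So $(z_iz_j)^2=1$ whenever $i\neq j$. Each $z_i$ maps to a $3$-cycle on $\{i,\infty,\infty'\}$. By (P3), the subgroup $D/D_0$ generated by the $z_i$ maps isomorphically onto $\Alt(I)$. As $\langle g\rangle=\langle g^3,g^{4\kappa}\rangle$, the subgroup $D$ is normal in $B$, and $B/D$ is a finite metacyclic group generated by the images of $a$ and $g^3$.

Thus $B/\langle a^p\rangle$ is a central extension of a finite group. Its commutator subgroup is finite by Schur's theorem, and its abelianization is finite, so $B$ is finite. It maps onto $\Sym(I)$ because $\bar g$ is odd. Also $AD_0=D$, so $A$ maps onto $\Alt(I)$.

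Since $C\cap D=D_0$, the group $C/D_0$ embeds in $B/D$. Hence $C$ has a series of normal subgroups of $B$ with four cyclic factors, and in particular $C$ is generated by four elements. The perfect group $A$ centralizes each of these factors, so it centralizes $C$ by the three subgroups lemma. It follows that $A$ is a perfect central extension of $\Alt(I)$, and $|A\cap C|\leq2$.

Finally, in $B/A$ the element $g^{4\kappa}$ lies in the image of $D_0$, which normalizes $\langle a\rangle$. So $\langle a\rangle$ has normal image in $B/A$, with cyclic quotient of order dividing $4\kappa$. Hence $|B:A|$ divides $4\kappa$ times the number in (\ref{ordera}). This is coprime to $3(\kappa+2)$, by the choice of $s$.
\end{proof}

For $X\subseteq I$ with $|X|\geq5$, let $B_X$ be the preimage of $\Sym(X)$ in $B$, and let $A_X$ be the commutator subgroup of $A\cap B_X$. Then $A_X$ is perfect, $A\cap B_X=A_X(A\cap C)$, and $B=AB_X$. Any subgroup of $A$ with image $\Alt(X)$ has commutator subgroup $A_X$. For two such sets $X$ and $Y$ we have
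\begin{align}
\langle A_X,A_Y\rangle&=A_{X\cup Y}&&\text{if }X\cap Y\neq\emptyset,\label{meet}\\
[A_X,B_Y]&=1&&\text{if }X\cap Y=\emptyset.\label{apart}
\end{align}
Indeed, the left side of (\ref{meet}) is perfect and has image $\Alt(X\cup Y)$. For (\ref{apart}), commutation with an element of $B_Y$ is a homomorphism from the perfect group $A_X$ to the center of $A$.

\subsection{Adjoining a generator at no cost}

Put $d:=g^4a$. The affine map $i\mapsto\lambda^4i+1$ has one fixed point $f\neq0$ and two cycles of length $\kappa$. The permutation $\bar d$ is obtained from it by inserting $\infty$ and $\infty'$ into the cycle through $0$. So the orbits of $\bar d$ give a partition
\[ I=\Delta\cup\Delta'\cup\{f\},\qquad |\Delta|=\kappa+2,\quad|\Delta'|=\kappa. \]
The order $|d|$ of $d$ divides $2\kappa(\kappa+2)|B:A|$, and hence is coprime to $3$. Put
\[ w:=d^{\,2\kappa|B:A|}. \]
By Lemma~\ref{base}, $\bar w$ is a cycle with support $\Delta$. Since $w$ is the square of an element of $A\cap B_\Delta$, we have $w\in A_\Delta$.

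Let $m$ be a positive integer coprime to $|d|$ and to $|B:A|$, to be specified later, and define
\[ \Gamma:=\langle\, B,x\mid x^m=1,\ [x,d]=1\,\rangle. \]
The group $B$ is a retract of $\Gamma$, and we regard it as a subgroup. Choose $\sigma\in A_{I\setminus\{f\}}$ such that $\bar\sigma$ is a $3$-cycle $(i,i',i'')$ with $i\in\Delta$ and $i',i''\in\Delta'$, and put
\[ r_0:=\sigma x\sigma^{-1}x^{-1}. \]

\begin{lemma}\label{gamma}
\begin{enumerate}
\item[(a)] $\Gamma$ has a presentation with two generators and two relations.
\item[(b)] $\Gamma$ is the normal closure of $A\cup\{xg\}$.
\item[(c)] In any quotient of $\Gamma$ in which $r_0$ commutes with $w$, the element $x$ centralizes $A_{I\setminus\{f\}}$, and in particular $r_0=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $mm'\equiv1\bmod|d|$. The substitution $u=xd^{m'}$ shows that $\Gamma=\langle B,u\mid u^m=d\rangle$. The new relation reads $a=g^{-4}u^m$, and we use it to eliminate $a$. What remains are the generators $g,u$ and the two relations in (\ref{B}).

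(b) Modulo this normal closure, the order of $x=g^{-1}$ divides both $m$ and $|B:A|$. So $x=g=1$, and then $a=1$ by the first relation in (\ref{B}).

(c) The element $x$ commutes with $w$, which is a power of $d$. Hence in the quotient $\sigma x\sigma^{-1}$ commutes with $w$, that is, $x$ commutes with $w^{\sigma}$. So $x$ commutes with $[\sigma,w]=(w^{\sigma})^{-1}w$ and with all its conjugates under $\langle d\rangle$. The image of $[\sigma,w]$ in $\Sym(I)$ is the $3$-cycle $(i,i\bar w,i')$. As $|\Delta|$ and $|\Delta'|$ are coprime, its conjugates under $\langle\bar d\rangle$ are the $3$-cycles $(j,j\bar w,j')$ with $j\in\Delta$ and $j'\in\Delta'$. These generate $\Alt(I\setminus\{f\})$. Thus $x$ centralizes a subgroup of $A$ containing $A_{I\setminus\{f\}}$.
\end{proof}

\subsection{A homomorphism onto the classical group}\label{hom}

We treat two cases at once. In \emph{case (a)}, $\tG$ is any of the groups in Section~\ref{class} and $G:=\tG$. In \emph{case (b)}, $\tG$ is a spin group with $q$ odd and $G:=\tG/\langle-1\rangle$ is the corresponding group $\Omega^{\eps}_N(q)$. Elements and subgroups of $\tG$ keep their names in $G$.

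The group $B$ has been fixed once and for all. So if $n$ exceeds an absolute constant, we can partition the indices into \emph{blocks} $W_i=\{i\}\times\{1,\ldots,k\}$, for $i\in I$, and a remainder $E$, such that
\[ k\text{ is even},\qquad 2|B|+3\ell+6\leq|E|\leq k. \]
Write $W_X$ for the union of the blocks $W_i$ with $i\in X$. The group $\Sym(I)$ permutes the blocks through the first coordinate. Since $k$ is even, this makes it a subgroup of $\tG$.

Split $E$ into sets $E_0$ and $E_1$ with
\[ \ell\leq|E_1|<\ell+|B|,\qquad k+|E_0|\equiv1\bmod|B|. \]
Choose disjoint subsets $J,J'$ of $E_0$, with $|J|$ as in Lemma~\ref{small} and $|J'|=4$. Let $G_J=\langle h,y\rangle$ as in that lemma. We need four further elements of $\tG$.

\begin{itemize}
\item Let $\pi$ be a cycle with support $W_f\cup E_0$ that runs first through $W_f$ and then through $E_0$, ending at $e\in E_0$. Its length is coprime to $|B|$, and in particular to $6$.
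\item Let $h_1\in G_{E_1}$ be a conjugate of $h$ under $\Alt(E)$.
\item Let $\tau\in\Alt(E)$ be an involution that fixes $J\cup J'$ pointwise and maps $E_1$ into $E_0$. There is room for it by the lower bound on $|E|$.
\item In case (a) put $y':=1$. In case (b), take vectors $v_1,\ldots,v_4$, one in each of the hyperbolic planes labelled by $J'$, whose squares in the Clifford algebra are $1,1,1,2$. Put $y':=\frac12\,v_1(v_1+v_2)v_3v_4$.
\end{itemize}

In case (b), $y'$ has norm $1$ and so lies in $G_{J'}$. It centralizes $G_J$, since the even Clifford algebras of orthogonal subspaces commute. The factors $v_1(v_1+v_2)=1+v_1v_2$ and $v_3v_4$ commute and have fourth powers $-4$ and $4$. Hence $(y')^4=-1$.

Now put
\[ \theta:=\tau yy'\in G_E,\qquad \xi:=\pi h_1\in G_{W_f\cup E}. \]
In each product the factors commute. So $\theta^4=(y')^4$, which is trivial in $G$. Let $m$ be the order of $\xi$. It is the product of the length of $\pi$ and a power of $3$, so it is coprime to $|d|$ and $|B:A|$, as required.

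The element $\theta$ centralizes $\Sym(I)$, and $\xi$ centralizes $\Sym(I\setminus\{f\})$. Therefore
\[ \varphi(a):=\bar a,\qquad\varphi(g):=\bar g\theta,\qquad\varphi(x):=\xi \]
defines a homomorphism $\varphi\colon\Gamma\to G$; note here that $\varphi(d)=\bar d$ fixes $f$. For $b\in B$ we have $\varphi(b)=\bar b\,\theta^{\nu}$, where $\nu$ is the exponent sum of $g$ in a word for $b$. In particular, $\varphi(b)=\bar b$ for $b\in A$, and $\varphi(r_0)=1$. For $X\subseteq I$ we write
\[ H_X:=G_{W_X\cup E}. \]

\begin{lemma}\label{onto}
Let $f\in X\subseteq I$ and $|X|\geq5$. Then $\varphi(\langle x,B_X\rangle)=H_X$. Moreover, $H_X$ is generated by $c$ of the $H_X$-conjugates of $\varphi(A_X)$, one of which is $\varphi(A_X)$ itself.
\end{lemma}

\begin{proof}
Put $H:=\varphi(\langle x,B_X\rangle)$, so that $H\leq H_X$. Since $\pi$ and $h_1$ commute and have coprime orders, both lie in $H$.

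For $i\in X$, let $\pi_i$ be the conjugate of $\pi$ by an element of $\varphi(A_X)$ that takes $W_f$ to $W_i$. For $i\neq j$, the product $\pi_i\pi_j^{-1}$ is a single cycle with support $W_i\cup W_j\cup\{e\}$. Two such cycles, for disjoint pairs $\{i,j\}$, meet only in $e$. Hence
\begin{equation}\label{cycles}
\Alt(W_X\cup\{e\})\leq\langle\pi_i\pi_j^{-1}\mid i,j\in X\rangle.
\end{equation}
Take a $3$-cycle through $e$ whose other two points lie in $W_X\setminus W_f$. Conjugating it by the powers of $\pi$ shows that $\Alt(W_X\cup E_0)\leq H$.

If $b\in B_X$ maps to an odd permutation of $X$, then $\varphi(b)=\bar b\,\theta^{\nu}$ with $\nu$ odd and $\bar b\in\Alt(W_X)$. So $\theta\in H$. Now $\theta$ conjugates the alternating group on $(W_X\cup E_0)\setminus(J\cup J')$ in the same way as $\tau$ does, and the image of this set under $\tau$ contains $W_X\cup E_1$. Hence $\Alt(W_X\cup E)\leq H$. It follows that $H$ contains $\tau$, $yy'$ and $h$. As $y'$ centralizes $G_J=\langle h,y\rangle$, the commutator subgroup of $\langle h,yy'\rangle$ is $G_J$. So $H=H_X$ by (\ref{spread}).

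For the second statement, note that $\pi_i\pi^{-1}=\bar b^{-1}\cdot\pi\bar b\pi^{-1}$ if $\bar b\in\varphi(A_X)$ takes $W_f$ to $W_i$. By (\ref{cycles}), the group generated by $\varphi(A_X)$ and $\pi\varphi(A_X)\pi^{-1}$ contains $\Alt(W_X)$. Since $|E|\leq k$, two conjugates of $\Alt(W_X)$ generate $\Alt(W_X\cup E)$. So four conjugates of $\varphi(A_X)$ generate a group containing $\Alt(W_X\cup E)$. By Lemma~\ref{small}(b) and (\ref{spread}), this alternating group and $2\ell+3$ of its conjugates generate $H_X$. We have used $4(2\ell+4)=c$ conjugates of $\varphi(A_X)$.
\end{proof}

Taking $X=I$, we see that $\varphi$ is surjective.

\subsection{Relations on ten blocks}

Fix a set $S$ of ten points with $f\in S\subseteq\Delta'\cup\{f\}$, and put
\[ \Lambda:=\langle x,B_S\rangle,\qquad\Lambda_0:=\Lambda\cap\ker\varphi. \]
Let $K$ be the normal closure of $\Lambda_0\cup\{r_0\}$ in $\Gamma$. Then $K\leq\ker\varphi$.

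\begin{lemma}\label{local}
The map $\Gamma/K\to G$ induced by $\varphi$ is a perfect central extension.
\end{lemma}

\begin{proof}
We work in $\Gamma/K$, where $\varphi$ is injective on $\Lambda$. The subgroup $A\cap C$ lies in $\Lambda_0$ and so becomes trivial. By Lemma~\ref{gamma}(c), $x$ therefore centralizes the stabilizer of $f$ in $A$. Hence for $i\in I$ we can define $x_i:=x^b$, where $b$ is any element of $A$ taking $f$ to $i$. For $X\subseteq I$ with $|X|\geq5$, put
\[ \Lambda_X:=\langle B_X,\ x_i\ (i\in X)\rangle. \]
These groups increase with $X$, they are permuted by $A$ as the sets $X$ are, and $\Lambda_S=\Lambda$. By Lemma~\ref{onto} we have $\varphi(\Lambda_X)=H_X$. If $|X|\leq10$, then $\Lambda_X$ is conjugate to a subgroup of $\Lambda$, and so $\varphi$ maps $\Lambda_X$ isomorphically onto $H_X$.

Given a root $r$, choose a set $X$ of five points such that $r$ only involves indices in $W_X\cup E$. Let $\widehat U_r$ be the subgroup of $\Lambda_X$ that corresponds to $U_r$. It does not depend on $X$, because any two choices $X,X'$ can be compared inside $\Lambda_{X\cup X'}$. For the same reason, $\varphi$ maps $\langle\widehat U_{\pm r},\widehat U_{\pm r'}\rangle$ isomorphically onto the subgroup $\langle U_{\pm r},U_{\pm r'}\rangle$ of $G$, for any two roots $r,r'$.

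The Curtis--Tits theorem now gives a homomorphism $\psi\colon\tG\to\Gamma/K$ whose composition with $\varphi$ is the natural map $\tG\to G$. Its image contains $\widehat U_{\pm r}$ for each fundamental root $r$. A suitable element of $\langle\widehat U_{\pm r}\rangle$ conjugates $\widehat U_{r'}$ to $\widehat U_{r''}$, where $r''$ is the image of $r'$ under the reflection in $r$, since this too can be checked inside a group $\Lambda_X$ with $|X|\leq10$. So the image of $\psi$ contains every $\widehat U_r$, and hence every $\Lambda_X$ with $|X|=5$. These groups generate $\Gamma/K$. Thus $\psi$ is surjective, and the lemma follows.
\end{proof}

\subsection{The third relation}

We now replace all the relators that define $K$ by a single one.

\begin{lemma}\label{single}
There is an element $R\in K$ such that the quotient $\Gamma^*$ of $\Gamma$ by the normal closure of $R$ is a perfect central extension of $\Gamma/K$.
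\end{lemma}

\begin{proof}
We begin by listing the relators. By Lemma~\ref{onto} there are elements $\gamma_1=1,\gamma_2,\ldots,\gamma_c$ of $\Lambda$ such that the subgroup
\[ P:=\langle A_S^{\gamma_1},\ldots,A_S^{\gamma_c}\rangle \]
of $\Lambda$ satisfies $\varphi(P)=H_S=\varphi(\Lambda)$. Thus $\Lambda=P\Lambda_0$.

Since $B_S/C\cong\Sym(S)$, Lemma~\ref{base} shows that $\Lambda$ is generated by seven elements. By (P1) and (P2), applied to the quasisimple group $\Lambda/\Lambda_0\cong H_S$, the subgroup $\Lambda_0$ is the normal closure in $\Lambda$ of $58$ elements. For each of the seven generators of $\Lambda$, add to these an element of $\Lambda_0$ in the same right coset of $P$. This gives a set $\mathcal R\subseteq\Lambda_0$ of at most $65$ elements, with normal closure $\Lambda_0$ in $\Lambda$, such that $\Lambda=\langle P,\mathcal R\rangle$.

Let $\rho_1,\ldots,\rho_{t-1}$ be a list, with repetitions if necessary, of the elements
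\[ \gamma_j\rho\gamma_j^{-1}\qquad(\rho\in\mathcal R,\ 1\leq j\leq c). \]
Let $L$ be the normal closure of $A$ in $\Gamma$. As $B=AB_S$ and $P\leq L$, we have $\Gamma=L\Lambda=L\Lambda_0$. So we can choose $\rho_t\in\Lambda_0$ such that
\[ \rho_1\rho_2\cdots\rho_t\equiv xg\bmod L. \]

Since $\kappa\geq10t$, there are elements $\sigma_1,\ldots,\sigma_t$ of $A_{\Delta'\cup\{f\}}$ for which the sets $S_i:=S\bar\sigma_i$ are pairwise disjoint. Define
\[ r_i:=\rho_i^{\sigma_i}\quad(1\leq i\leq t),\qquad R:=r_0r_1\cdots r_t. \]
Then $R\in K$. Also $R\equiv xg\bmod L$, since $r_0$ and the $\sigma_i$ lie in $L$. By Lemma~\ref{gamma}(b), $\Gamma^*$ is the normal closure of the image of $A$, and in particular it is perfect. From now on we work in $\Gamma^*$.

First we recover the factor $r_0$. The element $w\in A_\Delta$ commutes with $x$, and by (\ref{apart}) it centralizes $B_{\Delta'\cup\{f\}}$. So it commutes with $r_1,\ldots,r_t$. As $R=1$, it also commutes with $r_0$. By Lemma~\ref{gamma}(c), $x$ centralizes $A_{I\setminus\{f\}}$, and we have $r_0=1$ and $r_1\cdots r_t=1$.

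Next we separate the remaining factors. By what we have just shown and by (\ref{apart}), $\Lambda$ centralizes $A_{I\setminus S}$. Hence $r_i$ centralizes $A_{I\setminus S_i}$. On the other hand,
\[ r_i=(r_1\cdots r_{i-1})^{-1}(r_{i+1}\cdots r_t)^{-1}, \]
so $r_i$ also centralizes $A_{I\setminus T_i}$, where $T_i$ is the union of the sets $S_j$ with $j\neq i$. The sets $I\setminus S_i$ and $I\setminus T_i$ cover $I$, and both contain $\Delta$. By (\ref{meet}), $r_i$ centralizes $A$. Since $\sigma_i\in A$, so does $\rho_i$.

By the choice of $\rho_1,\ldots,\rho_{t-1}$, it follows that $\mathcal R$ centralizes the subgroup
\[ P^*:=\langle A^{\gamma_1},\ldots,A^{\gamma_c}\rangle, \]
which contains both $A$ and $P$. But $\Gamma^*=\langle A,\Lambda\rangle=\langle P^*,\mathcal R\rangle$. Hence $P^*$ is a normal subgroup containing $A$, and so $P^*=\Gamma^*$. Thus $\mathcal R$ is central in $\Gamma^*$. The image of $K$ is the normal closure of $\mathcal R$ and $r_0=1$, so it is central as well.
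\end{proof}

\subsection{Conclusion}

By Lemma~\ref{gamma}(a), the group $\Gamma^*$ has the presentation
\[ \langle\, g,u\mid (a^s)^{g^3}=a^{s-1},\ (g^{\kappa}a)^4=a^p,\ R=1\,\rangle, \]
where $a$ stands for $g^{-4}u^m$. A composition of perfect central extensions is again a central extension. So by Lemmas~\ref{local} and~\ref{single}, $\varphi$ makes $\Gamma^*$ a perfect central extension of $G$.

In case (a) the group $G=\tG$ has trivial multiplier, and hence $\Gamma^*\cong\tG$. This proves part (a) of Theorem~\ref{main}.

In case (b), either $\Gamma^*\cong G$, or $\Gamma^*$ can be identified with the double cover $\tG$ of $G$. Suppose the latter. Then the relations (\ref{B}) hold in $\tG$ for $a=\pm\bar a$ and $g=\pm\bar g\theta$, with a suitable choice of signs. The first relation holds for $\bar a$ and $\bar g\theta$, and the integers $s$ and $s-1$ have opposite parity, so we must have $a=\bar a$. Since $\kappa$ is odd, this gives
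\[ (g^{\kappa}a)^4=\theta^{4\kappa}=-1\neq1=a^p, \]
contrary to the second relation. Hence $\Gamma^*\cong G=\Omega^{\eps}_N(q)$, which proves part (b).

For part (c), write the given group as $\tG/Z$ with $Z\leq Z(\tG)$. If $Z$ is cyclic, we add one relation to the presentation in part (a). Otherwise $\tG/Z=\mathrm{P}\Omega^+_N(q)$ with $q$ odd and $4\mid N$. This is the quotient of $\Omega^+_N(q)$ by its center of order $2$, and we add one relation to the presentation in part (b). The proof of Theorem~\ref{main} is complete.

\begin{thebibliography}{99}

\bibitem{CHRR} C.~M. Campbell, G.~Havas, C.~Ramsay and E.~F. Robertson, On the efficiency of the simple groups of order less than a million and their covers, \emph{Experiment. Math.} 16 (2007), 347--358.

\bibitem{CR} C.~M. Campbell and E.~F. Robertson, A deficiency zero presentation for $\SL(2,p)$, \emph{Bull. London Math. Soc.} 12 (1980), 17--20.

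\bibitem{Car} R.~D. Carmichael, \emph{Introduction to the Theory of Groups of Finite Order}, Ginn, Boston, 1937.

\bibitem{GLS} D.~Gorenstein, R.~Lyons and R.~Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., Providence, 1998.

\bibitem{GKKL1} R.~M. Guralnick, W.~M. Kantor, M.~Kassabov and A.~Lubotzky, Presentations of finite simple groups: a quantitative approach, \emph{J. Amer. Math. Soc.} 21 (2008), 711--774.

\bibitem{GKKL2} R.~M. Guralnick, W.~M. Kantor, M.~Kassabov and A.~Lubotzky, Presentations of finite simple groups: a computational approach, \emph{J. Eur. Math. Soc.} 13 (2011), 391--458.

\bibitem{GS} R.~M. Guralnick and J.~Saxl, Generation of finite almost simple groups by conjugates, \emph{J. Algebra} 268 (2003), 519--571.

\bibitem{LO} C.~R. Leedham-Green and E.~A. O'Brien, Presentations on standard generators for classical groups, arXiv:1811.00685.

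\bibitem{Lee} D.~Leemans, String C-group representations of almost simple groups: a survey, arXiv:1910.08843.

\bibitem{LL} D.~Leemans and M.~W. Liebeck, Chiral polyhedra and finite simple groups, \emph{Bull. London Math. Soc.} 49 (2017), 581--592.

\bibitem{LSV} D.~Leemans, E.~Schulte and H.~Van Maldeghem, Groups of Ree type in characteristic 3 acting on polytopes, arXiv:1501.01125.

\bibitem{LS} M.~W. Liebeck and A.~Shalev, Classical groups, probabilistic methods, and the $(2,3)$-generation problem, \emph{Ann. of Math.} 144 (1996), 77--125.

\bibitem{MS} P.~McMullen and E.~Schulte, \emph{Abstract Regular Polytopes}, Cambridge University Press, 2002.

\bibitem{Neu} B.~H. Neumann, On some finite groups with trivial multiplicator, \emph{Publ. Math. Debrecen} 4 (1956), 190--194.

\bibitem{Sun} J.~G. Sunday, Presentations of the groups $\SL(2,m)$ and $\PSL(2,m)$, \emph{Canad. J. Math.} 24 (1972), 1129--1131.

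\bibitem{Wil} J.~S. Wilson, Finite axiomatization of finite soluble groups, \emph{J. London Math. Soc.} 74 (2006), 566--582.

\end{thebibliography}

\end{document}
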